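\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb C}P^1}
\def\l{\lambda}
\def\M{{\cal M}}
\def\T{{\cal T}}
\def\L{{\cal L}}
\def\O{{\cal O}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\a{{\mathfrak a}}
\def\m{{\mathfrak m}}
\def\f{{\mathfrak f}}
\def\ad{\mathop{\rm ad}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\End{\mathop{\rm End}\nolimits}
\def\pb{{\bf p}}
\def\qb{{\bf q}}
\def\Thpq{\Theta\left[^{\pb}_{\qb}\right]}
\def\eop{\hfill$\diamond$\medskip}
\newtheorem{condition}{Condition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Solvability of matrix Riemann-Hilbert problems for generic positions of singularities}
\author{Claude}
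\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
We prove that an isomonodromic deformation with sufficiently many essential poles is a versal deformation of the underlying holomorphic bundle, outside a set of large codimension. This holds for each individual monodromy, in any matrix dimension, on a fixed compact Riemann surface of any genus. On $\CP$ it gives the following alternative. An $N\times N$ Riemann-Hilbert problem with non-resonant exponents of zero sum is solvable for generic positions of singularities, unless all but fewer than $N^4$ of its exponent matrices lie, modulo scalars, in a proper monodromy-invariant Lie subalgebra of $sl(N)$. For Zariski dense monodromy resonances are allowed. With $2N^4$ essential poles the tau-function has a reduced divisor of zeros, and with $3N^4$ this divisor is normal. As applications we find which theta-functions vanish identically on Hurwitz spaces of large genus, and we prove the conjecture of Bujokas and Patel that the syzygy bundles of a general branched covering of $\CP$ of large genus are balanced.

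\vskip0.5cm
{\it subjclass:} Primary 34M50; Secondary 34M56, 14H60, 14H30.

\section{Introduction}

By the theorem of Bolibruch and Kostov, every irreducible monodromy representation is realized by a Fuchsian system (see \cite{AB}). The integer parts of the exponents of this system are chosen in the course of the proof. In the theory of isomonodromic deformations the situation is different: the exponents are prescribed, and the positions of singularities vary. If such a Riemann-Hilbert (RH) problem is solvable for one position, then it is solvable outside the zeros of the tau-function \cite{JMU}, which form the Malgrange divisor $(\vartheta)$ \cite{Mal}. This theorem does not tell whether a single solvable position exists.

The difficulty is visible in Korotkin's solution \cite{Kor} of RH problems with quasi-permutation monodromies. This solution is written in terms of the Szeg\"o kernel of a branched covering, and it exists as long as a certain theta-function is non-zero. The exceptional set is a divisor in the space of all monodromy data. For a given monodromy, however, it may contain all positions of singularities; this happens for odd half-integer characteristics. Two questions arise, for quasi-permutation and for arbitrary monodromy alike. Which RH problems are unsolvable for every position of singularities? For the remaining ones, what is the structure of the Malgrange divisor?

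Both questions concern the holomorphic bundle which carries the isomonodromic connection. In dimension $2$ the generic bundle was determined by Heu \cite{Heu}, and the orders of movable poles were studied by Bolibruch \cite{Bol}. In higher dimension, generic stability on curves of genus at least $2$ was asserted in \cite{BHH}. Landesman and Litt \cite{LL} found counterexamples. They proved that, for irreducible monodromy, consecutive Harder-Narasimhan slopes of the generic bundle differ by at most $1$, and that this bundle is semistable if its rank is small compared with the genus. On $\CP$ the first of these results still allows the largest and the smallest splitting indices to differ by $N-1$, so it does not decide solvability for $N\geq3$.

In this paper we answer both questions for problems with many poles. The main result (theorem \ref{main}) says that by moving the poles one obtains {\it all} small deformations of the bundle, within the structure group generated by the exponent matrices. This is true outside a set whose codimension grows linearly with the number of poles. No genericity of the monodromy is assumed, and the Riemann surface is kept fixed. On $\CP$ we obtain a necessary and sufficient condition of generic solvability: apart from the Fuchs relation, the only obstruction is an element of the fundamental group of the structure group (theorem \ref{solv}). When the structure group is $SL(N)$ there is no obstruction, the tau-function satisfies an analog of Riemann's singularity theorem, and the divisor $(\vartheta)$ is reduced and normal (theorem \ref{zeros}). The number of poles needed for solvability is $N^4$. We do not know the optimal number, but we show that it is at least of order $N^2$.

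The results apply to finite monodromy groups, where they describe direct images of structure sheaves of branched coverings. For the standard representation of the symmetric group, the generic direct image was found by Ballico \cite{Bal} on $\CP$; on other curves it was studied by Deopurkar and Patel \cite{DP}, who proved that it is a general bundle when there are many branch points. We treat all finite groups and all components of Hurwitz spaces, with a bound independent of the order of the group. Bujokas and Patel \cite{BP} conjectured that all syzygy bundles of a general $d$-sheeted covering of $\CP$ are balanced when its genus $g$ is large. They proved this for the first bundle, and for all of them when $g\equiv1$ mod $d$. We prove the conjecture in general (theorem \ref{syz}), using results of Castryck, Vermeulen and Zhao \cite{CVZ} and of Marin \cite{Marin}.

Our main tool is the observation, used in \cite{Heu,BHH,LL}, that a large gap between slopes forces a subbundle to be preserved by the connection. The new step is to apply it to an auxiliary bundle, obtained from the adjoint bundle by allowing poles in the directions of the residues. A formula for the commutator of two such sections shows that a large gap then produces a Lie subalgebra.

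The paper is organized as follows. In section 2 we formulate the RH problem and define isomonodromic families and their essential poles. In section 3 we introduce the auxiliary bundle and derive the variational formulas. The main theorem is proved in section 4. Section 5 deals with solvability and with the zeros of the tau-function. Section 6 is devoted to quasi-permutation monodromies and branched coverings.

\section{Riemann-Hilbert problem and isomonodromic families of bundles}

\subsection{Riemann-Hilbert problem, tau-function and Malgrange divisor}

Let $N\geq2$, and let $T_1,\dots,T_M$ be $N\times N$ matrices such that the matrices $\M_m=e^{2\pi iT_m}$ satisfy $\M_M\cdots\M_1=I$. We call $T_m$ the {\it exponent matrices}; they need not be diagonalizable. By $T_m^0$ we denote their traceless parts. Let $\T$ be the universal covering of the space of $M$-tuples of distinct points of $\C$. A point $t\in\T$ determines points $\l_1,\dots,\l_M$ and standard loops $l_1,\dots,l_M$ around them, based at $\infty$. The RH problem is as follows.

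{\it Find an invertible holomorphic matrix $\Psi(\l)$ on the universal covering of $\CP\setminus\{\l_1,\dots,\l_M\}$ such that}
\begin{enumerate}\it
\item $\Psi(\infty)=I$;
\item continuation along $l_m$ multiplies $\Psi$ by $\M_m$ on the right;
\item near $\l_m$, on the branch reached along $l_m$, we have $\Psi=G_m(\l)(\l-\l_m)^{T_m}$, where $G_m$ is holomorphic and invertible at $\l_m$.
\end{enumerate}

A solution satisfies a Fuchsian system $\Psi_\l=\sum_m A_m(\l-\l_m)^{-1}\Psi$. The residues $A_m$ solve the Schlesinger system, and the tau-function is defined by
$$
d\ln\tau=\sum_{k<m}\tr(A_kA_m)\,d\ln(\l_k-\l_m)\;.
$$

Glue the flat bundle with monodromies $\M_m$ to trivial bundles near the points $\l_m$, which carry the connections $d-T_m\,dz/z$, $z=\l-\l_m$. This gives a holomorphic bundle $E$ on $\CP\times\T$ with a flat logarithmic connection \cite{Mal}. Its restriction to $\CP\times\{t\}$ splits:
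$$
E_t=\O(k_1)\oplus\dots\oplus\O(k_N)\;,\qquad k_1\geq\dots\geq k_N\;,\qquad \sum_jk_j=\sum_m\tr T_m\;.
$$
It is called {\it balanced} if $k_1-k_N\leq1$, that is, if $H^1(\End E_t)=0$. The RH problem is solvable at $t$ iff $E_t$ is trivial. A necessary condition is the Fuchs relation
\be
\sum_m\tr T_m=0\;.\label{fuchs}
\ee
Assuming (\ref{fuchs}), put
$$
h(t)=\dim H^0(E_t(-1))=\sum_j\max(k_j,0)\;.
$$
Locally on $\T$ there is a square holomorphic matrix $\Phi(t)$ with kernel $H^0(E_t(-1))$ and cokernel $H^1(E_t(-1))$, which represents the direct image of $E(-1)$. If the RH problem is solvable for some $t$, then $\tau$ is holomorphic on $\T$ and equals $\det\Phi$ up to a nowhere vanishing factor \cite{Mal,Pal}. The divisor of zeros of $\tau$ is the Malgrange divisor $(\vartheta)$.

\subsection{Isomonodromic families and essential poles}

Let $X$ be a compact Riemann surface of genus $g_X$. Let now $\T$ be any connected complex manifold with a locally biholomorphic map $t\mapsto(\l_1,\dots,\l_M)$ to the space of $M$-tuples of distinct points of $X$. Denote by $D_m\subset X\times\T$ the graph of $\l_m$. If $x$ is a local parameter on $X$, then $D_m$ has the local equation $z=x-x(\l_m)=0$. A tangent vector $\xi$ to $\T$ has coordinates $\xi_m=\xi(x(\l_m))$. We lift $\xi$ to $X\times\T$ so that $\xi(x)=0$; then $\xi(z)=-\xi_m$.

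Fix a non-zero semisimple complex Lie algebra $\h$, and put $n=\dim\h$.

\begin{definition}
An isomonodromic family is a locally trivial holomorphic bundle of Lie algebras $\g$ on $X\times\T$ with fiber $\h$, with a flat connection $\nabla$ outside $\bigcup D_m$ which respects the commutator. It is required that near each point of $D_m$, in a suitable trivialization,
\be
\nabla=d-\ad T_m\,\frac{dz}{z}\;,\qquad T_m\in\h\;.\label{local}
\ee
\end{definition}

For the RH problem one takes any semisimple subalgebra $\h\subset sl(N)$ containing all $T_m^0$. It defines a subbundle $\g\subset\End E$, and the elements appearing in (\ref{local}) are $T_m^0$. The choice $\h=sl(N)$ is always possible.

Let $\Gamma\subset{\rm Aut}\,\h$ be the monodromy group of $\nabla$ on $X\setminus\{\l_1,\dots,\l_M\}$. The constant section $T_m$ is horizontal. By parallel transport we regard it as an element of the fiber at the base point, defined up to the action of $\Gamma$. The pole $\l_m$ is {\it non-resonant} if no non-zero integer is an eigenvalue of $\ad T_m$. We say that the family {\it has $K$ essential poles} if at least one of the following conditions holds.

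\begin{condition}\label{c1}
For every proper $\Gamma$-invariant subalgebra $\m\subset\h$ there are at least $K$ non-resonant poles with $T_m\notin\m$.
\end{condition}

\begin{condition}\label{c2}
The algebra $\h$ is simple, the Zariski closure of $\Gamma$ contains the group of inner automorphisms, and $e^{2\pi i\ad T_m}\neq1$ for at least $K$ poles.
\end{condition}

Both conditions involve only the monodromy data and do not depend on $t$.

The variation of the bundle $\g_t=\g|_{X\times\{t\}}$ is measured by the Kodaira-Spencer map
$$
\kappa_t:\;T_t\T\to H^1(X,\g_t)\;.
$$
If $\kappa_t$ is onto, then the family is {\it versal} at $t$: near $t$ it is induced from the Kuranishi family of $\g_t$ by a submersion, so it contains all small deformations of this bundle of Lie algebras. We denote by $\Sigma\subset\T$ the set of points where $\kappa_t$ is not onto.

\section{Vector bundles. Variational formulas}

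\subsection{Harder-Narasimhan filtration}

The slopes of a vector bundle $U$ on $X$ are the ratios of degree to rank of the successive quotients of its Harder-Narasimhan filtration. For real $p$ we denote by $U^p$ the largest term of this filtration all of whose slopes are $\geq p$. The slopes of $U/U^p$ are then $<p$. On $\CP$ the subbundle $U^p$ is the sum of the summands $\O(k)$ with $k\geq p$. We use the following standard facts (see \cite{HL}, sections 1.3, 2.3 and 3.1).

\begin{enumerate}
\item[(a)] A homomorphism $U\to V$ maps $U^p$ to $V^p$. A subsheaf of $U/U^p$ of rank $\rho$ has degree $\leq p\rho$. A quotient bundle of $U^p$ of rank $\rho$ has degree $\geq p\rho$. If all slopes of $U$ exceed $2g_X-2$, then $H^1(X,U)=0$.
\item[(b)] The slopes of $U\otimes V$ are the sums of slopes of $U$ and $V$. The fiber of $(\End U)^q$ at a point consists of the linear maps which send the fiber of $U^p$ to the fiber of $U^{p+q}$ for all $p$.
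\item[(c)] In a holomorphic family of bundles parametrized by a manifold, the slopes are constant on some non-empty open subset, and over this subset the bundles $U_t^p$ form subbundles $U^p$ of the family.
\end{enumerate}
Statement (c) is usually given for algebraic families. It applies here since a holomorphic family is locally induced from an algebraic one.

\subsection{Sections with poles along the residues}

Let $S$ be a set of indices with $T_m\neq0$. Denote by $\g_S$ the sheaf of meromorphic sections of $\g$ which are holomorphic outside $\bigcup_{m\in S}D_m$ and near $D_m$, $m\in S$, have the form
\be
s=\alpha(t)\frac{T_m}{z}+a\;,\label{sect}
\ee
with $\alpha$ and $a$ holomorphic. This is a vector bundle of rank $n$ which contains $\g$ as a subsheaf.

\begin{lemma}\label{ks}
The class $\kappa_t(\xi)$ is represented, up to sign, by the polar parts $\xi_mT_m/z$. If $H^1(X,\g_{S,t})=0$ for some $S$, then $t\notin\Sigma$. The set $\Sigma$ is analytic.
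\end{lemma}

{\it Proof.} Outside the poles, $\nabla_\xi$ is a holomorphic lift of $\xi$ to $\g$. Near $D_m$ we have $\nabla_\xi=\xi+\xi_m\ad T_m/z$, and $\xi$ itself is a holomorphic lift. The differences of these lifts form the Kodaira-Spencer cocycle. Therefore, on vectors supported in $S$, the map $\kappa_t$ is, up to sign, the first map of the exact sequence
$$
H^0(\g_{S,t}/\g_t)\to H^1(\g_t)\to H^1(\g_{S,t})\to0\;.
$$
This gives the second statement. If $S$ consists of all $m$ with $T_m\neq0$, then $H^1(\g_{S,t})$ is the cokernel of $\kappa_t$. Hence $\Sigma$ is analytic by semicontinuity.
\eop

For a section (\ref{sect}) put
$$
R_m(s)=\alpha\frac{T_m}{z}+[T_m,a]\;.
$$
The operator $R_m$ preserves $z\g_S$, and it induces an endomorphism of the bundle $\g_S|_{D_m}$. It controls the poles of both the derivative and the commutator.

\begin{lemma}\label{var}
Let $s$ and $s'$ be sections of $\g_S$ near $D_m$, $m\in S$, with coefficients $\alpha$ and $\alpha'$. Then, modulo $\g_S$,
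\be
\nabla_\xi s\equiv\frac{\xi_m}{z}R_m(s)\;,\label{der}
\ee
\be
[s,s']\equiv\frac1z\left\{\alpha R_m(s')-\alpha'R_m(s)\right\}\;.\label{com}
\ee
\end{lemma}

{\it Proof.} Since $[T_m,T_m]=0$ and $\xi(1/z)=\xi_m/z^2$, we have
$$
\nabla_\xi s=\xi(\alpha)\frac{T_m}{z}+\xi(a)+\frac{\xi_m}{z}\left\{\alpha\frac{T_m}{z}+[T_m,a]\right\}\;,
$$
$$
[s,s']=[a,a']+\frac1z\left\{\alpha[T_m,a']-\alpha'[T_m,a]\right\}\;.
$$
The last expression in braces equals $\alpha R_m(s')-\alpha'R_m(s)$.
\eop

\subsection{Motion of poles along a submanifold}

Let $Y\subset\T$ be a connected locally closed submanifold of codimension at most $c$. To {\it shrink} $Y$ means to replace it by a non-empty connected open subset. After shrinking, each $\l_m$ is either constant on $Y$ or has nowhere vanishing differential. In the second case we call the pole {\it moving}. At most $c$ poles are not moving. From now on $S$ is the set of moving poles with $T_m\neq0$. We restrict $\g$ and $\g_S$ to $X\times Y$ and shrink $Y$ so that (c) holds for both.

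For $c=0$ the next lemma is a form of the argument of \cite{Heu,BHH,LL}.

\begin{lemma}\label{trans}
Let $U$ be $\g$ or $\g_S$, and let $p$ be real. For every $\xi$ tangent to $Y$, the operator $\nabla_\xi$ maps $U^p$ to $U^{p-c-1}$ outside the poles. For $m\in S$, the operator $\ad T_m$ (if $U=\g$) or $R_m$ (if $U=\g_S$) maps $U^p|_{D_m}$ to $U^{p-c-1}|_{D_m}$.
\end{lemma}

{\it Proof.} The space $T_tY$ has codimension at most $c$ in the space $\C^M$ with coordinates $\xi_m$. It is spanned by its non-zero vectors of minimal support, and each of these has at most $c+1$ non-zero coordinates. Let $\xi$ be such a vector. By the Leibniz rule and (\ref{local}), (\ref{der}), the operator $\nabla_\xi$ induces a homomorphism of bundles on $X$,
$$
U^p_t\to\left(U_t/U_t^{p-c-1}\right)\otimes\O\Big(\sum_{\xi_m\neq0}\l_m\Big)\;.
$$
The slopes of the target are $<p$, so this homomorphism vanishes. The first statement follows by linearity in $\xi$. If $m\in S$, then some vector of minimal support has $\xi_m\neq0$. The vanishing of the polar part at $\l_m$ gives the second statement.
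\eop

\begin{lemma}\label{low}
For $m\in S$, the element $T_m$ lies in the fiber of $\f=\g^{-c-1}$ at every point of $D_m$.
\end{lemma}

{\it Proof.} By lemma \ref{trans} and (b), $\ad T_m$ lies in the fiber of $(\End\g_t)^{-c-1}$. The Killing form is non-degenerate, so orthogonal projection with respect to the trace form is a holomorphic left inverse $\End\g_t\to\g_t$ of $\ad$. By (a) it maps $(\End\g_t)^{-c-1}$ to $\g_t^{-c-1}$.
\eop

Let $\a\subset\g$ be a subbundle on $X\times Y$, and fix $t\in Y$. Parallel transport turns $\a_t$ into a holomorphic family of subspaces $\a(u)\subset\h$, where $u$ runs over the universal covering of $X\setminus\{\l_1,\dots,\l_M\}$. Deck transformations act on these subspaces through $\Gamma$.

\begin{lemma}\label{inv}
Suppose that $\a$ is preserved outside the poles by $\nabla_\xi$ for all $\xi$ tangent to $Y$. Let $m\in S$. Then:
\begin{enumerate}
\item every $\a(u)$ is preserved by all $\Gamma$-conjugates of $e^{2\pi i\ad T_m}$;
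\item if $\l_m$ is non-resonant and $T_m$ lies in $\a$ at all points of $D_m$, then every $\a(u)$ contains the $\Gamma$-orbit of $T_m$.
\end{enumerate}
\end{lemma}

{\it Proof.} Choose a local vector field $\xi$ on $Y$ with $\xi_m\neq0$. Its integral curves in $X\times Y$ are transversal to $D_m$. Hence a neighbourhood of $(\l_m,t)$ is filled by integral discs, each with coordinate $z$. On such a disc $\a$ is a subbundle preserved by the connection (\ref{local}). Its fibers at $z\neq0$ are therefore preserved by the monodromy of this connection, which is the constant operator $e^{2\pi i\ad T_m}$.

Under the assumptions of the second statement, the image of the constant section $T_m$ in $\g/\a$ is horizontal on the disc and vanishes at $z=0$. If this image were not identically zero, its order of vanishing would be a positive integer eigenvalue of $\ad T_m$. Hence $T_m$ lies in $\a$ on the whole disc.

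Both the operator $e^{2\pi i\ad T_m}$ and the section $T_m$ are horizontal. So we have shown that $\a(u)$ is preserved by the former, or contains the latter, for $u$ in an open set. By analytic continuation this holds for all $u$. Deck transformations give the same for all conjugates.
\eop

\section{Versality of isomonodromic deformations}

The following theorem is the main result of the paper.

\begin{theorem}\label{main}
Let $c\geq0$ be an integer. Suppose that an isomonodromic family has $K$ essential poles, where
\be
K\geq2g_Xn+(c+1)(n^2+1)\;.\label{bound}
\ee
Then the family is versal outside an analytic subset $\Sigma\subset\T$ of codimension greater than $c$.
\end{theorem}

{\it Proof.} Assume the contrary. Then $\Sigma$ contains a connected submanifold $Y$ of codimension at most $c$ in $\T$. We shrink $Y$ and define $S$ as in section 3.3.

We first find a gap between the slopes of $\g_S$. Put
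$$
p_j=2g_X-1+j(c+1)\;,\qquad j=0,\dots,n\;.
$$
By lemma \ref{ks}, $H^1(\g_{S,t})\neq0$ for $t\in Y$. Hence, by (a), the rank of $\g_S^{p_0}$ is less than $n$. The $n+1$ nested subbundles $\g_S^{p_0}\supset\dots\supset\g_S^{p_n}$ have ranks between $0$ and $n-1$, so two consecutive ones coincide:
$$
F:=\g_S^{p_j}=\g_S^{p_{j-1}}\neq\g_S\;,\qquad 1\leq j\leq n\;.
$$
The slopes of $F$ are $\geq p_j\geq0$, and the slopes of $\g_S/F$ are $<p_{j-1}$. The case $F=0$ is allowed. By lemma \ref{trans}, $F$ is preserved outside the poles by all $\nabla_\xi$ with $\xi$ tangent to $Y$, and $F|_{D_m}$ is preserved by $R_m$ for $m\in S$.

Next we show that $F$ is closed under the commutator. Let $s,s'$ be sections of $F$ near $D_m$, $m\in S$. Then $R_m(s)$ and $R_m(s')$ belong to $F+z\g_S$. By (\ref{com}), the image of $[s,s']$ in $\g_S/F$ has no pole on $D_m$. Elsewhere $\g_S=\g$, and no pole can occur. Thus the commutator defines a holomorphic homomorphism
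$$
F\otimes F\to\g_S/F\;.
$$
The slopes of the source are $\geq2p_j>p_{j-1}$, so this homomorphism is zero.

Let $\a$ be the saturated subsheaf of $\g$ which coincides with $F$ outside the poles. It is a subbundle outside a set of codimension $2$ in $X\times Y$, and such a set projects to a proper analytic subset of $Y$. After shrinking $Y$ we may assume that $\a$ is a subbundle. We may also assume that, for each $m\in S$, the element $T_m$ lies in $\a$ either at all points of $D_m$ or at none. Let $S_0\subset S$ be the set of indices of the second kind. We fix $t\in Y$ and estimate $|S_0|$ in two ways.

The spaces $\a(u)$ are proper subalgebras of $\h$, and lemma \ref{inv} applies to them. We claim that
\be
|S_0|\geq K-c\;.\label{many}
\ee
Suppose that condition \ref{c1} holds. The intersection $\m=\bigcap_u\a(u)$ is a proper $\Gamma$-invariant subalgebra. There are at least $K$ non-resonant poles with $T_m\notin\m$, and at least $K-c$ of them belong to $S$. By the second part of lemma \ref{inv} these belong to $S_0$.

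Suppose that condition \ref{c2} holds. At least $K-c>0$ indices in $S$ have $e^{2\pi i\ad T_m}\neq1$. Take one of them. The $\Gamma$-conjugates of this operator generate a group whose Zariski closure is a non-trivial normal subgroup of the group of inner automorphisms. The latter group is simple. By the first part of lemma \ref{inv}, each $\a(u)$ is therefore an ideal. Hence $\a=0$ and $S_0=S$, which proves (\ref{many}) in this case too.

To bound $|S_0|$ from above we restrict all bundles to $X\times\{t\}$. By lemma \ref{low}, for each $m\in S$ the bundle $\f$ has a local section $f_m$ whose value at $\l_m$ is $T_m$. Let $\f_S\subset\g_S$ be the sheaf generated by $\f$ and by the sections $f_m/z$. Let $Q_0$ be the image of $\f$ in $\g/\a$, and let $Q_1$ be the image of $\f_S$ in $\g_S/F$. Both are sheaves of meromorphic sections of $\g/\a$. They have the same rank $\rho\leq n$, and $Q_0\subset Q_1$. For $m\in S_0$ the image of $f_m/z$ has a pole, so it does not belong to $Q_0$. Therefore, by (a),
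$$
|S_0|\leq\deg Q_1-\deg Q_0\leq\rho\,p_{j-1}+\rho(c+1)=\rho\,p_j\leq n(2g_X-1)+(c+1)n^2\;.
$$
On the other hand, (\ref{bound}) and (\ref{many}) give $|S_0|\geq2g_Xn+(c+1)n^2+1$. This is a contradiction.
\eop

\begin{remark}\rm
By the Riemann-Roch theorem, $\dim H^1(\g_t)\geq n(g_X-1)$. So versality requires at least $n(g_X-1)$ poles, and the coefficient of $g_X$ in (\ref{bound}) is optimal up to the factor $2$.
\end{remark}

\begin{corollary}\label{stab}
Let $g_X\geq2$. Let $E_t$ be an isomonodromic family of rank $N$ bundles on $X$, with connections of the form $d-T_m\,dz/z$ near the poles. Suppose that the family of traceless endomorphisms has $2g_XN^2+N^4$ essential poles. Then $E_t$ is stable for generic $t$, and the projective bundles $P(E_t)$ fill a set with non-empty interior in their moduli space.
\end{corollary}

{\it Proof.} Here $n=N^2-1$, so (\ref{bound}) holds with $c=0$. At a point outside $\Sigma$ the family contains all small deformations of $P(E_t)$. Every bundle on $X$ has arbitrarily small stable deformations \cite{NR}, and the non-stable members of a family form an analytic subset.
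\eop

\section{Solvability of the Riemann-Hilbert problem}

\subsection{Criterion of generic solvability}

We return to $X=\CP$ and to the notation of section 2.1. Let $\h\subset sl(N)$ be a semisimple subalgebra containing all $T_m^0$. Let $H\subset SL(N)$ be the connected group with Lie algebra $\h$, and let $\tilde H$ be its universal covering. Put
$$
\zeta=\exp(2\pi iT_M^0)\cdots\exp(2\pi iT_1^0)\in\tilde H\;,
$$
where the exponentials are taken in $\tilde H$. If (\ref{fuchs}) holds, then $\zeta$ lies in the kernel of $\tilde H\to H$, which is $\pi_1(H)$.

\begin{theorem}\label{solv}
Suppose that the family $\g\subset\End E$ defined by $\h$ has $n^2+1$ essential poles. Then:
\begin{enumerate}
\item $H^1(\CP,\g_t)=0$ for all $t$ outside a proper analytic subset of $\T$;
\item if (\ref{fuchs}) holds and $\zeta=1$, then the RH problem is solvable for all $t$ outside a proper analytic subset. Otherwise it is solvable for no $t$.
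\end{enumerate}
\end{theorem}

{\it Proof.} By theorem \ref{main}, $\Sigma\neq\T$. Apply section 3.3, with $c=0$, to an open set $Y\subset\T\setminus\Sigma$. By lemmas \ref{ks} and \ref{low}, the map $\kappa_t$ factors through $H^1(\g_t^{-1})$ for $t\in Y$. This space vanishes, because $\g_t^{-1}$ is a sum of line bundles of degrees $\geq-1$. Since $\kappa_t$ is onto, $H^1(\g_t)=0$. The first statement follows by semicontinuity.

For the second statement we may assume (\ref{fuchs}). Multiplication of $\Psi$ by $\prod_m(\l-\l_m)^{-\tr T_m/N}$ reduces the problem to the case $T_m=T_m^0$. The gluing of section 2.1 can then be done in $H$. It gives a principal $H$-bundle with associated vector bundle $E_t$.

If $\zeta=1$, the gluing can be done in $\tilde H$. By Grothendieck's theorem \cite{Gro}, the resulting principal bundle is induced by a cocharacter $\mu$ of a maximal torus of $\tilde H$, that is, by an element of the coroot lattice. The bundle $\g_t$ contains the summand $\O(\alpha(\mu))$ for every root $\alpha$. If $H^1(\g_t)=0$, then $|\alpha(\mu)|\leq1$ for all roots. The only element of the coroot lattice with this property is zero. Hence $E_t$ is trivial.

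Conversely, let $E_t$ be trivial. Then the cocharacter of the principal $H$-bundle acts trivially on $\C^N$, so this bundle is trivial. It therefore lifts to $\tilde H$ together with its connection. The lifted connection has monodromy $\exp(2\pi iT_m^0)\in\tilde H$ along $l_m$, and the relation between the loops gives $\zeta=1$.
\eop

For $\h=sl(N)$ the group $H$ is simply connected, and $n^2+1\leq N^4$. We obtain the alternative announced in the abstract.

\begin{corollary}\label{alt}
Assume the Fuchs relation (\ref{fuchs}). The RH problem is solvable for generic positions of singularities in each of the following cases:
\begin{enumerate}
\item no two eigenvalues of the same $T_m$ differ by a non-zero integer, and every proper monodromy-invariant subalgebra of $sl(N)$ misses at least $N^4$ of the matrices $T_m^0$;
\item the monodromy group has Zariski dense image in $PGL(N)$, and at least $N^4$ of the matrices $\M_m$ are not scalar.
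\end{enumerate}
\end{corollary}

\begin{remark}\rm
In the first case $N^4$ cannot be replaced by a number of order smaller than $N^2$. Let $N$ be odd, and let $K<(N^2-1)/4$ be even. Choose at least $K$ elements of $sl(2)$ with irrational eigenvalues, whose exponentials generate a Zariski dense subgroup of $SL(2)$ and have product $-I$. Let $T_m$ be their images in the irreducible representation of dimension $N$. The corresponding $PSL(2)$-bundle does not lift to $SL(2)$. Hence $E_t=\bigoplus_{|a|\leq(N-1)/2}\O(a\ell)$ with $\ell$ odd, and $h(t)\geq(N^2-1)/8$ for all $t$.

Let $\pi_m$ be the spectral projector of $T_m$ onto the highest weight line. Add $\pi_m$ to $T_m$ at $K/2$ poles, and subtract it at $K/2$ other poles. The monodromy and (\ref{fuchs}) are preserved, and no resonance appears. The number $h(t)$ drops by at most $K/2$, so the new problem is never solvable. The $sl(2)$-module $sl(N)$ is a sum of non-isomorphic irreducible modules with zero weight vectors $(\ad f)^k(e^k)$, $1\leq k<N$, where $e,f$ are the raising and lowering operators. Each of these vectors has non-zero trace pairing with $\pi_m$. For $k=1$ this contribution cannot cancel that of $T_m$, by irrationality. So none of the $K$ modified matrices lies, modulo scalars, in a proper invariant subspace, and condition \ref{c1} holds with this $K$.
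\end{remark}

\subsection{Zeros of the tau-function}

For a splitting type $k=(k_1,\dots,k_N)$ put
$$
u(k)=\dim H^1(\End E_t)=\sum_{i<j}\max(k_i-k_j-1,\,0)\;.
$$

\begin{theorem}\label{zeros}
Assume (\ref{fuchs}), and suppose that the family with $\h=sl(N)$ has $(c+1)N^4$ essential poles. Then:
\begin{enumerate}
\item outside an analytic set $\Sigma$ of codimension greater than $c$, the multiplicity of the zero of $\tau$ at $t$ equals $h(t)$, and the locus of each splitting type $k$ is empty or smooth of codimension $u(k)$;
\item if $c\geq1$, the Malgrange divisor is reduced. At a generic point of each of its components the splitting type is $(1,0,\dots,0,-1)$, and the solution $\{A_m\}$ of the Schlesinger system has a pole of order at most two;
\item if $c\geq2$, the Malgrange divisor is normal.
\end{enumerate}
\end{theorem}

{\it Proof.} By theorem \ref{solv} the tau-function is defined. By theorem \ref{main}, ${\rm codim}\,\Sigma>c$. Let $t\notin\Sigma$. Since $H^1(\CP,\O)=0$, the map $\kappa_t$ is onto $H^1(\End E_t)$.

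Near $t$ we can choose the matrix $\Phi$ of size $h=h(t)$, with $\Phi(t)=0$. Its derivative along $\xi$ is the cup product with $\kappa_t(\xi)$, which acts from $H^0(E_t(-1))$ to $H^1(E_t(-1))$. The latter space is dual to $H^0(E_t^*(-1))$. To show that $\det\Phi$ has multiplicity exactly $h$, it suffices to find one class in $H^1(\End E_t)$ for which the cup product is invertible.

Choose points $x_1,\dots,x_h$, and vectors $v_i$ and covectors $\varphi_i$ in the fibers of $E_t$ at these points. The class with polar parts $v_i\otimes\varphi_i/(\l-x_i)$ gives the pairing
$$
(a,b)\mapsto\sum_{i=1}^h\varphi_i(a(x_i))\,b(x_i)(v_i)\;,\qquad a\in H^0(E_t(-1)),\quad b\in H^0(E_t^*(-1))\;.
$$
For a generic choice, the $h$ functionals of $a$ form a basis of the dual space, and so do the $h$ functionals of $b$. The pairing is then non-degenerate.

Along a submanifold of constant splitting type the family is locally trivial, so the Kodaira-Spencer map vanishes on its tangent spaces. Hence, in a versal family, the locus of type $k$ has codimension at least $u(k)$. The base of the Kuranishi family of $E_t$ has dimension $u(k)$, so there this locus is an isolated point. Its preimage under a submersion is smooth of codimension $u(k)$. This proves the first statement.

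The equality $h(t)=1$ means that the type is $(1,0,\dots,0,-1)$. If $h(t)\geq2$, then either $k_1\geq2$ or $k_2\geq1$, and either $k_N\leq-2$ or $k_{N-1}\leq-1$. In all four cases $u(k)\geq3$. Thus $d\tau\neq0$ on $(\vartheta)$ outside the union of $\Sigma$ and a set of codimension at least $3$ in $\T$. For $c\geq1$ it follows that $(\vartheta)$ is reduced and has the stated generic type. For $c\geq2$ it is a hypersurface which is smooth in codimension one, and hence normal.

It remains to bound the order of the pole. Near a generic point of $(\vartheta)$ we have $H^1(E_t)=0$. So we can take for $\Phi$ the evaluation map from $H^0(E_t)$ to the fiber at $\infty$. Its determinant has a simple zero. Therefore the global frame of $E_t$ normalized at $\infty$ has at most a simple pole on $(\vartheta)$. By Serre duality the same holds for the dual frame. The matrix $A_m$ is the matrix of the residue $T_m$ in this frame, so its pole has order at most two.
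\eop

\section{Quasi-permutation monodromies and branched coverings}

\subsection{Theta-functions on Hurwitz spaces}

Let $\Pi:\L\to\CP$ be a connected $N$-sheeted covering of genus $g$, with $M=2g+2N-2$ simple branch points which have distinct projections $\l_m$. It varies with $t\in\T$, together with a canonical basis of cycles. Denote its period matrix by ${\bf B}$. Let $\Delta$ be the spin bundle of zero characteristic. For fixed $\pb,\qb\in\C^g$ let $\chi$ be the flat line bundle with multipliers $e^{2\pi ip_\alpha}$, $e^{-2\pi iq_\alpha}$.

Consider the RH problem solved in \cite{Kor} by the Szeg\"o kernel with characteristic $[\pb,\qb]$, all constants $r_m^{(j)}$ of that paper being zero. Its bundle is given by $E_t^*(-1)=\Pi_*(\Delta\otimes\chi)$. Thus $h(t)=\dim H^0(\L,\Delta\otimes\chi)$, and the problem is solvable iff $\Thpq(0|{\bf B})\neq0$. By \cite{Kor}, the tau-function equals this theta-function up to a nowhere vanishing factor.

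The monodromy is induced from a local system of rank one on $\L$ with the branch points removed. The square of this local system is $\chi^2$, or its dual. If the sheets $a$ and $b$ meet over $\l_m$, then $\M_m$ interchanges the corresponding coordinate lines and fixes the other basis vectors. The non-zero exponents are $\pm1/4$. Therefore
\be
T_m=v\,e_{ab}+w\,e_{ba}\;,\qquad vw\neq0\;,\label{off}
\ee
where $e_{ab}$ are the matrix units.

\begin{theorem}\label{theta}
Let $N\geq3$ and $2g+2N-2\geq N^4$. The function $\Thpq(0|{\bf B})$ vanishes identically on $\T$ iff $[\pb,\qb]$ is an odd half-integer characteristic. If $2g+2N-2\geq2N^4$ and the characteristic is not half-integer, then its divisor of zeros is reduced.
\end{theorem}

{\it Proof.} Let $\m\subset sl(N)$ be a monodromy-invariant subalgebra containing at least one $T_m$. The monodromy permutes the coordinate lines by the full symmetric group. So $\m$ contains an element $X_{ab}=e_{ab}-\rho_{ab}e_{ba}$, $\rho_{ab}\neq0$, for each pair $a\neq b$. If for some pair it contains two such elements with different $\rho_{ab}$, then it contains all $e_{ab}$ and equals $sl(N)$.

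Suppose that $\m\neq sl(N)$, so that the numbers $\rho_{ab}$ are unique. For distinct $a,b,d$ we have $[X_{ab},X_{bd}]=e_{ad}-\rho_{ab}\rho_{bd}e_{da}$, whence $\rho_{ad}=\rho_{ab}\rho_{bd}$. After a diagonal conjugation all $\rho_{ab}$ equal $1$, and the $X_{ab}$ span $so(N)$. The monodromy permutes the lines $\C X_{ab}$, so it preserves the sum of squares of coordinates up to a factor. Each $\M_m$ fixes a basis vector, so this factor is $1$. Hence the non-zero entries of all $\M_m$ equal $\pm1$. It follows that $\chi^2$ is trivial, that is, the characteristic is half-integer.

If the characteristic is not half-integer, condition \ref{c1} therefore holds for $\h=sl(N)$ with $K=M$. The statements follow from corollary \ref{alt} and theorem \ref{zeros}.

If it is half-integer, we can choose a basis in which the non-zero entries of all $\M_m$ are $\pm1$. By (\ref{off}), $T_m$ is then proportional to $e_{ab}-e_{ba}$, and its conjugates span $so(N)$. So condition \ref{c1} holds for $\h=so(N)$ with $K=M$. Here $E_t\simeq E_t^*$ and $\g_t\simeq\Lambda^2E_t$. By theorem \ref{solv}, $k_1+k_2\leq1$ for generic $t$, so that $h(t)\leq1$. By Riemann's theorem, $h(t)$ has the parity of the characteristic. Thus it is generically $0$ in the even case, and it is never $0$ in the odd case.
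\eop

\subsection{Finite monodromy groups and syzygy bundles}

Let $G$ be a finite group, and let $V$ be an irreducible representation of dimension $N\geq2$. Consider a connected Galois covering of $X$ with group $G$. Let $E_V$ be the bundle with monodromy $V$ whose exponent matrices have eigenvalues in $[0,1)$. The duals of these bundles are the summands, other than the line bundles coming from characters of $G$, of the direct image of the structure sheaf of the covering. All poles are non-resonant.

Suppose that the local monodromies lie in given conjugacy classes which generate $G$. Let $\h$ be the Lie algebra generated by the traceless parts of the exponent matrices of all elements of these classes. It acts irreducibly on $V$, and hence it is semisimple. A proper $G$-invariant subalgebra of $\h$ misses one of the classes entirely. So, if each class occurs at least $K$ times, condition \ref{c1} holds. Theorems \ref{main} and \ref{solv} then describe the generic bundle $E_V$ on every component of the Hurwitz space, with a bound on $K$ which depends only on $N$ and $g_X$.

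We apply this to the symmetric group. A $d$-sheeted covering of $\CP$, $d\geq4$, has a relative canonical embedding into a projective bundle. The minimal resolution of its ideal involves the syzygy bundles $N_1,\dots,N_{d-3}$ on $\CP$ \cite{CE,BP}, of ranks
$$
\beta_i=\frac{i(d-2-i)}{d-1}\binom{d}{i+1}\;.
$$
We need two known results. Let $V_\nu$ be the irreducible representation of $S_d$ given by a partition $\nu$, and let $\nu'$ be the conjugate partition.

\begin{itemize}
\item (Castryck, Vermeulen and Zhao \cite{CVZ}.) For a simply branched covering, $N_i$ has, up to a common shift, the same splitting indices as the bundle $E_{V_\nu}$ of the Galois closure, where $\nu=(d-i-1,2,1^{i-1})$.
\item (Marin \cite{Marin}.) Let $\nu$ not be a hook. The derived algebra of the Lie algebra generated by the transpositions in $\End V_\nu$ is $sl(V_\nu)$ if $\nu\neq\nu'$. If $\nu=\nu'$, it is the Lie algebra of the non-degenerate bilinear form $Q$ with $Q(\sigma v,\sigma w)={\rm sgn}(\sigma)Q(v,w)$ for $\sigma\in S_d$. This form is symmetric if $(d-b)/2$ is even and skew otherwise, where $b$ is the length of the diagonal of $\nu$.
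\end{itemize}

\begin{theorem}\label{syz}
Let $d\geq4$ and $1\leq i\leq d-3$. If $2g+2d-2\geq\beta_i^4$, then the syzygy bundle $N_i$ of a general $d$-sheeted covering of $\CP$ of genus $g$ is balanced. In particular, the conjecture of Bujokas and Patel is true.
\end{theorem}

{\it Proof.} The Hurwitz space of simply branched coverings is irreducible by the theorem of Clebsch, and being balanced is an open condition. So it suffices to find one covering for which $E=E_V$ is balanced, where $V=V_\nu$ and $\nu=(d-i-1,2,1^{i-1})$. There are $M=2g+2d-2$ branch points. We choose the transpositions $\sigma_1,\dots,\sigma_M$ so that they generate $S_d$ and $\sigma_{2j-1}=\sigma_{2j}$ for all $j$.

The exponent matrices are $T_m=(I-\sigma_m)/4$. Their traceless parts generate the algebra $\h$ of Marin's theorem. All transpositions are conjugate, so condition \ref{c1} holds with $K=M\geq\beta_i^4\geq n^2+1$. By theorem \ref{solv}, $H^1(\g_t)=0$ for generic $t$. If $d\neq2i+2$, then $\nu\neq\nu'$ and $\h=sl(V)$, so $E_t$ is balanced.

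Let $d=2i+2$. Then $\nu=\nu'$ and $b=2$, so $Q$ is skew for odd $i$ and symmetric for even $i$. The two eigenspaces of a transposition are isotropic for $Q$, and each has dimension $\beta_i/2$. Hence $T_m^0=-\sigma_m/4$, and $Q$ extends to a non-degenerate pairing $E_t\otimes E_t\to\O(M/2)$. The numbers $\epsilon_j=k_j-M/4$ are therefore symmetric about zero, and $E_t$ is balanced iff $\epsilon_1\leq1/2$.

For odd $i$ we have $\g_t\simeq S^2E_t\otimes\O(-M/2)$. The vanishing of $H^1$ gives $2\epsilon_1\leq1$, as required.

For even $i$ we have $\g_t\simeq\Lambda^2E_t\otimes\O(-M/2)$, and the vanishing of $H^1$ gives $\epsilon_1+\epsilon_2\leq1$. If $M\equiv2$ mod $4$, all $\epsilon_j$ lie in $\frac12+{\mathbb Z}$. Since $\beta_i\geq4$, we have $\epsilon_2\geq1/2$, and so $\epsilon_1=1/2$.

Finally, let $i$ be even and $M\equiv0$ mod $4$. The matrices $T_m^0$ are then the exponent matrices of an RH problem with bundle $E_t(-M/4)$ and with $H=SO(V)$. By theorem \ref{solv} it remains to check that $\zeta=1$ in ${\rm Spin}(V)$. The pair $\sigma_{2j-1}=\sigma_{2j}=\sigma$ contributes the factor
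$$
\omega_\sigma=\exp(-\pi\sqrt{-1}\,\sigma)\in{\rm Spin}(V)\;,
$$
where $\sigma$ is regarded as an element of $so(V)$. This factor projects to $-I$, so it is central. All transpositions are conjugate under the alternating group. This group is perfect, since $d\geq6$, and so it acts through $SO(V)$. Hence $\omega_\sigma=\omega$ does not depend on $\sigma$, and $\zeta=(\omega^2)^{M/4}$.

The element $\omega^2$ is the class in $\pi_1(SO(V))={\mathbb Z}/2$ of the cocharacter with $\beta_i/2$ coordinates equal to $\pm1$. It is trivial if $\beta_i/2$ is even. This is the case, because
$$
\beta_i=\frac{i^2}{2i+1}\binom{2i+2}{i+1}
$$
is divisible by $4$ for even $i$. Thus $\zeta=1$, and $E_t(-M/4)$ is trivial for generic $t$.
\eop

\begin{thebibliography}{99}

\bibitem{AB} D.V.Anosov, A.A.Bolibruch, {\it The Riemann-Hilbert problem}, Aspects of Mathematics E22, Vieweg (1994).

\bibitem{Bal} E.Ballico, A remark on linear series on general $k$-gonal curves, Boll. Un. Mat. Ital. A (7) {\bf 3} (1989) 195--197.

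\bibitem{BHH} I.Biswas, V.Heu, J.Hurtubise, Isomonodromic deformations of logarithmic connections and stability, Math. Ann. {\bf 366} (2016) 121--140.

\bibitem{Bol} A.A.Bolibruch, On orders of movable poles of the Schlesinger equation, J. Dynam. Control Systems {\bf 6} (2000) 57--74.

\bibitem{BP} G.Bujokas, A.Patel, Invariants of a general branched cover of ${\mathbb P}^1$, Int. Math. Res. Not. (2021); arXiv:1504.03756.

\bibitem{CE} G.Casnati, T.Ekedahl, Covers of algebraic varieties I, J. Algebraic Geom. {\bf 5} (1996) 439--460.

\bibitem{CVZ} W.Castryck, F.Vermeulen, Y.Zhao, Scrollar invariants, syzygies and representations of the symmetric group, J. Reine Angew. Math. {\bf 796} (2023) 117--159.

\bibitem{DP} A.Deopurkar, A.Patel, Vector bundles and finite covers, Forum Math. Sigma {\bf 10} (2022) e40.

\bibitem{Gro} A.Grothendieck, Sur la classification des fibr\'es holomorphes sur la sph\`ere de Riemann, Amer. J. Math. {\bf 79} (1957) 121--138.

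\bibitem{Heu} V.Heu, Stability of rank 2 vector bundles along isomonodromic deformations, Math. Ann. {\bf 344} (2009) 463--490.

\bibitem{HL} D.Huybrechts, M.Lehn, {\it The geometry of moduli spaces of sheaves}, 2nd edition, Cambridge University Press (2010).

\bibitem{JMU} M.Jimbo, T.Miwa, K.Ueno, Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I, Physica D {\bf 2} (1981) 306--352.

\bibitem{Kor} D.Korotkin, Solution of matrix Riemann-Hilbert problems with quasi-permutation monodromy matrices, Math. Ann. {\bf 329} (2004) 335--364.

\bibitem{LL} A.Landesman, D.Litt, Geometric local systems on very general curves and isomonodromy, J. Amer. Math. Soc. {\bf 37} (2024) 683--729.

\bibitem{Mal} B.Malgrange, Sur les d\'eformations isomonodromiques I. Singularit\'es r\'eguli\`eres, in {\it Math\'ematique et Physique}, Progr. Math. {\bf 37}, Birkh\"auser (1983) 401--426.

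\bibitem{Marin} I.Marin, L'alg\`ebre de Lie des transpositions, J. Algebra {\bf 310} (2007) 742--774.

\bibitem{NR} M.S.Narasimhan, S.Ramanan, Deformations of the moduli space of vector bundles over an algebraic curve, Ann. of Math. {\bf 101} (1975) 391--417.

\bibitem{Pal} J.Palmer, Zeros of the Jimbo, Miwa, Ueno tau function, J. Math. Phys. {\bf 40} (1999) 6638--6681.

\end{thebibliography}

\end{document}
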